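\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\eps{\varepsilon}
\newcommand\dd{\mathrm{d}}
\newcommand\D{\mathrm{D}}
\newcommand\V{\mathcal{V}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Vortex nucleation for GP]{Vortex nucleation by a moving plate and the critical velocity for the Gross--Pitaevskii equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

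\begin{abstract}
We prove that a thin impenetrable plate, set in motion in a Gross--Pitaevskii fluid at rest, sheds vorticity into the bulk. This holds in dimensions two and three, for every rigid motion that displaces fluid, at every small Mach number that is large compared with the square root of the relative thickness of the plate. We deduce a lower bound on the number of vortices, counted on generic level sets near zero or by phase winding on a grid. For a planar plate whose thickness is of the order of the healing length $\eps$, we also show that no vortex forms in the bulk when the Mach number is small compared with $\sqrt\eps/|\log\eps|$. This establishes the predicted $\sqrt\eps$ law for the critical velocity, up to a logarithm.
\end{abstract}
\maketitle

\section{Introduction}

We study the Gross--Pitaevskii equation
\begin{equation}\label{GP}\tag{GP}
ih\,\partial_tu+\frac{h^2}{2}\Delta u+\frac1{\mu^2}\big(1-|u|^2-W\big)u=0,\qquad u(0)=u_0,
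\end{equation}
on $\R^d$, $d\in\{2,3\}$, with $u\to1$ at infinity. The potential $W=W(t,x)\ge0$ represents a rigid obstacle, whose size and typical speed are taken as units. The speed of sound is then $1/\mu$, so that $\mu$ is the Mach number. The quantum of circulation is $2\pi h$, and the healing length is
\[
\eps=\mu h .
\]
After conjugation and a rescaling of time, \eqref{GP} is the equation considered by Chauleur and Kemlin \cite{CK}. They prove the convergence of splitting schemes, and use them to observe the vortices created by translating and rotating obstacles.

This creation of vortices is the basic mechanism by which superfluidity breaks down. Since the work of Frisch, Pomeau and Rica \cite{FPR}, simulations \cite{HB} and experiments \cite{Kwon} have shown that an obstacle leaves the fluid irrotational below a critical velocity, and emits vortices above it. Sharp edges lower this velocity. For a thin plate, formal arguments and simulations give a critical Mach number of order $\sqrt\eps$, see \cite{KTK,FJR}. For an airfoil, Musser, Proment, Onorato and Irvine \cite{MPOI} find that the emitted vortices build up the classical Kutta circulation, which amounts to a number of vortices of order $1/h$.

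The rigorous results known to us describe other situations. Stationary flows past an obstacle are constructed in \cite{Maris,AB,LW}, and those of Lin and Wei \cite{LW} may carry a vortex near the boundary. The semiclassical limit outside an obstacle is justified in \cite{LZ} while the limiting flow is smooth. The theory of vortex motion \cite{CJ,LX,JS} follows vortices that are present initially. Enciso and Peralta-Salas \cite{EP} obtain creation and reconnection of vortex lines, without an obstacle, by a special choice of the initial data. For classical gases, Elling \cite{Elling} proves that there is no steady subsonic irrotational flow past an inclined plate, and argues that corners must therefore generate vorticity. We know of no earlier proof that a moving obstacle sheds vorticity into a Gross--Pitaevskii fluid initially at rest.

We give such a proof for thin plates, and we locate the threshold in dimension two. The formation of a vortex is not a perturbative process, and we do not try to follow it. The argument rests on two facts. First, if no vorticity appears, then the work of the plate is exactly the energy of the potential flow, so that no energy is left for oscillations or concentration. Second, the potential flow requires the edge of the plate to pull on the fluid, whereas a repulsive potential can only push. The ambient pressure can make up for this only if the plate is thick enough or slow enough, and this comparison produces the threshold.

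The suction at an edge is classical in aerodynamics \cite{Saffman}. We compute it as the derivative of an energy with respect to the size of the plate, as is done for cracks \cite{Rice}. Below the threshold we use the modulated energy method \cite{Brenier,LZ}, with the energy splitting of Lassoued and Mironescu \cite{LM}.

Section~\ref{sec:main} contains the setting and the statements. Section~\ref{sec:balance} collects the balance laws for \eqref{GP} and for the potential flow. Nucleation is proved in Section~\ref{sec:nucleation}, and the vortices are counted in Section~\ref{sec:count}. Section~\ref{sec:sub} treats subcritical speeds. Three technical lemmas are proved in the appendices.

The letters $c,C$ denote positive constants that may depend on the dimension, the time intervals and the motion, but not on $h$, $\mu$, $W$ or $u_0$. We write $a\lesssim b$ for $a\le Cb$.

\section{Main results}\label{sec:main}

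\subsection{Functional framework}
Fix $T>0$ and a smooth rigid motion
\[
x=y(t)+O(t)z,\qquad O(t)\in SO(d),\quad 0\le t\le T .
\]
Its velocity field $b(t,x)=y'+O'O^{T}(x-y)$ is affine in $x$, with antisymmetric Jacobian matrix $\D b$. We assume that the motion starts from rest: $b(0,\cdot)=0$. Functions, sets and vector fields defined in the variable $z$ are carried along by the motion, and keep the same name.

Write $z=(z',z_d)$. The plate and its neighbourhoods are
\[
S=\{|z'|\le1,\ z_d=0\},\qquad S_\delta=\{|z'|\le1+\delta,\ |z_d|\le\delta\}.
\]
Thus $S$ is a segment or a disc, with unit normal $\nu=O(t)e_d$. Throughout, $\mu\le1$ and $\eps\le\delta\le1/2$. The obstacle is a smooth function $W=W(z)\ge0$ such that
\begin{equation}\label{W}\tag{W}
W=0\ \text{ outside }S_{2\delta},\qquad W\ge\delta^{-4}\ \text{ on }S_\delta,\qquad z'\cdot\nabla_{z'}W\le0 .
\end{equation}
An example is $W=\delta^{-4}\zeta_0((|z'|-1)/\delta)\,\zeta_0(|z_d|/\delta)$, where $\zeta_0$ is smooth and nonincreasing, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

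We take $u_0-1\in H^k(\R^d)$ for all $k$. Then \eqref{GP} has a unique solution with $u-1\in\mathcal C([0,T];H^k)$ for all $k$, see \cite[Propositions 3.1 and 3.2]{CK}. Its density, current and energy are
\[
n=|u|^2,\qquad j=h\Im(\bar u\nabla u),\qquad
E(t)=\int_{\R^d}\frac{h^2}2|\nabla u|^2+\frac{(1-n)^2}{2\mu^2}+\frac{Wn}{\mu^2}.
\]
The vorticity is $\curl j$, a scalar if $d=2$ and a vector if $d=3$. The fluid at rest is described by the ground state $\eta=\eta(z)$, the positive minimizer of the energy. By Lemma~\ref{lem:ground}, its energy is at most $C\delta/\mu^2$.

\subsection{The potential flow}
A field $v\in L^2(\R^d;\R^d)$ is \emph{admissible} at time $t$ if $\dv v=0$ in $\R^d$ and the normal trace $(v-b)\cdot\nu$ vanishes on the relative interior of $S$. The \emph{potential flow} $v_*(t)$ is the admissible field of least norm, and we set
\[
G(t)=\frac12\int_{\R^d}|v_*(t)|^2 .
\]
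It is the only admissible field that is irrotational outside $S$ (Lemma~\ref{lem:orth}). It is therefore the flow that Kelvin's circulation theorem would predict at small Mach number. Note that $G(t)>0$ unless $b(t)\cdot\nu$ vanishes identically on $S$.

\subsection{Nucleation and critical velocity}
For $\kappa>0$, consider the region
\[
Q_\kappa=\{(t,x):\ 0<t<T,\ \kappa<\dist(z,S)<1/\kappa\},
\]
and denote by $Q_\kappa(t)$ its section at time $t$.

\begin{theorem}[Nucleation]\label{thm:main}
Let $d\in\{2,3\}$, and let $I\subset(0,T)$ be an open interval on which $G\not\equiv0$. There is $\kappa\in(0,1/2)$, depending only on $d$, $T$, $I$ and the motion, with the following property. Assume \eqref{W} and
\begin{equation}\label{super}
\mu\le\kappa,\qquad \eps\le\delta\le\kappa\mu^2,\qquad E(0)\le\kappa .
\end{equation}
Then there is $\xi\in\mathcal C_c^\infty(Q_\kappa)$, with $|\xi|\le1$ and $\|\xi\|_{\mathcal C^2}\le1/\kappa$, such that
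\begin{equation}\label{vort}
\int_0^T\!\!\int_{\R^d}\xi\cdot\curl j\ \ge\ \kappa .
\end{equation}
Moreover, the energy exceeds that of the potential flow:
\begin{equation}\label{excess}
\int_I\big(E(t)-G(t)\big)\,\dd t\ \ge\ \kappa .
\end{equation}
\end{theorem}

The theorem applies to $u_0=\eta$ whenever $C\sqrt\delta\le\mu\le\kappa$. This includes the semiclassical limit $h\to0$ for a fixed thin obstacle at a fixed subsonic speed, as well as regimes in which $\mu\to0$. Since $\xi$ varies on a fixed scale, \eqref{vort} says that a net circulation of order one has been carried to a distance of order one from the plate. In terms of quantized vortices, it reads as follows.

\begin{corollary}[Number of vortices]\label{cor:count}
Under the assumptions of Theorem~\ref{thm:main}, the following holds.

\medskip\noindent
\textbf{(Level sets).} Let $0<r\le1/4$. For all $a$ in the disc $\{a\in\C:|a|<r\}$, except in a subset of relative measure at most $C(r+\mu/r)$,
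\[
\int_0^T\mathcal H^{d-2}\big(\{x\in Q_\kappa(t):u(t,x)=a\}\big)\,\dd t\ \ge\ \frac{\kappa}{4\pi h}.
\]
For almost every $(t,a)$, this level set consists of points of degree $\pm1$ if $d=2$, and of smooth curves around which $u-a$ has degree $\pm1$ if $d=3$.

\medskip\noindent
\textbf{(Grids).} Let $d=2$ and $C\eps\mu\le s\le h/C$. Let $\deg_s(t,x)\in\mathbb Z$ be the winding number computed from the phases of $u(t)$ at the four corners of $x+[0,s]^2$, as in \eqref{deg} below. Then
\[
\int_0^T\frac1{s^2}\int_{Q_\kappa(t)}|\deg_s(t,x)|\,\dd x\,\dd t\ \ge\ \frac{\kappa}{4\pi h}.
\]
\end{corollary}

The last integrand in $t$ is the number of vortices detected on a grid of mesh size $s$, averaged over the translations of the grid. For small $\mu$ one may take $r=\sqrt\mu$ and $s=\eps$.

Our second theorem shows that the condition $\delta\le\kappa\mu^2$ is close to optimal.

\begin{theorem}[Superfluidity]\label{thm:sub}
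Let $d=2$. There are $\kappa',A,C>0$, depending only on $T$ and the motion, with the following property. Assume \eqref{W} with $\delta=\eps$ and $|\nabla W|\le\eps^{-6}$. Let $u_0=\eta$ and
\begin{equation}\label{subc}
\eps\le\kappa',\qquad h\le1,\qquad \mu\le\kappa'\frac{\sqrt\eps}{|\log\eps|}.
\end{equation}
Then, for all $t\in[0,T]$, we have $|u(t)|\ge1/2$ outside $S_{A\eps}$, and
\[
\|j(t)-v_*(t)\|_{L^2(\R^2\setminus S_{A\eps})}+|E(t)-E(0)-G(t)|\le C\sqrt{\eps|\log\eps|}.
\]
\end{theorem}

For a planar plate with $\delta=\eps$, the transition from potential flow to vortex shedding thus takes place in the range
\[
c\,\frac{\sqrt\eps}{|\log\eps|}\ \le\ \mu\ \le\ C\sqrt\eps .
\]

\begin{remark}
Theorem~\ref{thm:main} covers every translation that is not parallel to the plate and, in the plane, every nontrivial rotation. These are the two kinds of stirring simulated in \cite{CK}. The time $T$ may be arbitrarily short. On the other hand, the proof needs a thin impenetrable obstacle and a smooth start, so it does not cover the round Gaussian potentials of \cite{CK}.
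\end{remark}

\begin{remark}
We do not prove that the particular level $a=0$ is among the good levels of Corollary~\ref{cor:count}. The energy estimates used here do not control the phase of $u$ where $|u|\lesssim\mu$.
\end{remark}

\begin{remark}
For fixed parameters, the Lie and Strang splitting schemes converge to $u$ in $1+H^2$, uniformly on $[0,T]$ \cite[Section 2]{CK}. The proof of Corollary~\ref{cor:count} uses only \eqref{vort} and a bound on the energy. For small time steps, its conclusions therefore hold for the numerical solutions too, with half the lower bound.
\end{remark}

\section{Balance laws}\label{sec:balance}

\subsection{Mass, momentum and energy}
Set
\[
\Pi=h^2\Re(\nabla u\otimes\nabla\bar u),\qquad P=\frac{n^2-1}{2\mu^2}-\frac{h^2}4\Delta n .
\]
Since $\partial_tW=-b\cdot\nabla W$, equation \eqref{GP} gives
\begin{equation}\label{laws}
\partial_tn+\dv j=0,\qquad \partial_tj+\dv\Pi+\nabla P=-\frac{n\nabla W}{\mu^2},\qquad E'=-\frac1{\mu^2}\int n\,b\cdot\nabla W .
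\end{equation}
Hence, for every smooth field $B(t,x)$ with compact support,
\begin{equation}\label{mom}
\frac{\dd}{\dd t}\int B\cdot j-\int\big(\partial_tB\cdot j+\D B:\Pi+P\dv B\big)=-\frac1{\mu^2}\int n\,B\cdot\nabla W .
\end{equation}
By cutting off a stream function or a vector potential of $b$, we fix a smooth, compactly supported field $Y(t,x)$ with
\[
\dv Y=0,\qquad Y=b\ \text{ for }|z|\le4,\qquad Y(0,\cdot)=0 .
\]
For $B=Y$, the right-hand side of \eqref{mom} is $E'$. Therefore
\begin{equation}\label{energy}
E(t)-\int Y\cdot j=E(0)-\int_0^t\!\!\int\big(\partial_tY\cdot j+\D Y:\Pi\big).
\end{equation}

\begin{lemma}\label{lem:bound}
We have $E(t)\lesssim1+E(0)$ on $[0,T]$, and
\begin{equation}\label{inside}
\|n\|_{L^1(S_\delta)}\le\delta^4\mu^2E,\qquad\|j\|_{L^1(S_\delta)}\lesssim\delta^2\mu E .
\end{equation}
\end{lemma}

\begin{proof}
On a fixed ball, $\|n\|_{L^1}\lesssim1+\mu\sqrt E$, so that $\|j\|_{L^1}\lesssim1+E^{3/4}$. Also $\|\Pi\|_{L^1}\lesssim E$. The first claim follows from \eqref{energy} and Gronwall's lemma. The bounds \eqref{inside} follow from \eqref{W} and the Cauchy--Schwarz inequality.
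\end{proof}

\subsection{Identities for the potential flow}
Let $\V$ be the closed space of divergence-free $L^2$ fields whose normal trace vanishes on the relative interior of $S$. The set of admissible fields is $Y+\V$. Thus $v_*\perp\V$, and in particular $\int Y\cdot v_*=2G$.

\begin{lemma}\label{lem:orth}
A field $w\in L^2$ is orthogonal to $\V$ if and only if $\curl w=0$ in $\R^d\setminus S$. In particular, $v_*$ is the only admissible field that is irrotational outside $S$.
\end{lemma}

\begin{proof}
The condition is necessary, since $\V$ contains all divergence-free fields in $\mathcal C_c^\infty(\R^d\setminus S)$. Conversely, it implies that $w=\nabla p$ in $\R^d\setminus S$. Indeed, this set is simply connected if $d=3$, and if $d=2$ the circulation on large circles vanishes because $w\in L^2$.

If $p$ has bounded support and vanishes near the edge of $S$, Green's formula in the two half-spaces gives $\nabla p\perp\V$. The general case follows by approximating $\nabla p$ in $L^2$. One first truncates the values of $p$. One then cuts off near the edge, which has codimension two and hence zero capacity. At infinity one uses a logarithmic cutoff if $d=2$, and one subtracts a constant and uses Hardy's inequality if $d=3$.
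\end{proof}

On the plane of the plate, $b\cdot\nu=\alpha(t)+\beta(t)\cdot z'$ with smooth $\alpha,\beta$. In the variable $z$, the field $v_*$ depends linearly on $(\alpha,\beta)$, and it is harmonic outside $S$. Hence $G$ is smooth, and $v_*$ is smooth in $(t,x)$ away from the plate.

We now introduce a field that stretches the plate. Let $\zeta\in\mathcal C_c^\infty((-3,3))$ be equal to $1$ on $[-2,2]$, and set
\[
X_0(z')=\zeta(|z'|)z',\qquad X(z)=\Big(\big(z_d\zeta(z_d)\big)'X_0(z'),\ -z_d\zeta(z_d)\dv X_0(z')\Big).
\]
Then $X\in\V$, and $X=(z',-(d-1)z_d)$ near $S$. As a field carried by the motion, it satisfies $\partial_tX=\D b\,X-\D X\,b$.

\begin{lemma}\label{lem:pot}
For $0<t<T$,
\begin{align}
\int\big(\partial_tY\cdot v_*+\D Y:v_*\otimes v_*\big)&=G'(t),\label{potY}\\
\int\big(\partial_tX\cdot v_*+\D X:v_*\otimes v_*\big)&\ge d\,G(t).\label{potX}
\end{align}
\end{lemma}

\begin{proof}
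For a volume-preserving diffeomorphism $\Psi$, write $\Psi_*w=(\D\Psi\,w)\circ\Psi^{-1}$. This operation preserves the condition $\dv w=0$, and it maps fields tangent to $S$ to fields tangent to $\Psi(S)$.

Let $\Psi_s$ be the flow of $Y$ from time $t$ to time $t+s$. The field
\[
v_s=Y(t+s)+(\Psi_s)_*\big(v_*(t)-Y(t)\big)
\]
is admissible at time $t+s$. Changing variables, we get
\[
G(t+s)\le\frac12\|v_s\|_{L^2}^2=\frac12\int\big|Y(t+s)\circ\Psi_s+\D\Psi_s\,(v_*(t)-Y(t))\big|^2,
\]
with equality at $s=0$. Both sides are differentiable in $s$, so their derivatives agree at $s=0$. This gives $G'=\int v_*\cdot(\partial_tY+\D Y\,v_*)$, which is \eqref{potY}.

Next, fix $t$, and let $G_s$ be the energy of the potential flow for the plate $e^sS$ and the same field $b$. The flows generated by $\alpha$ and by $\beta$ are orthogonal, by the symmetry $z'\mapsto-z'$. If $G^\alpha$ and $G^\beta$ are their energies, then $G=G^\alpha+G^\beta$, and scaling gives
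\[
G_s=e^{ds}G^\alpha+e^{(d+2)s}G^\beta .
\]
For small $|s|$, the flow $\Xi_s$ of $X(t,\cdot)$ maps $S$ onto $e^sS$. So $b+(\Xi_s)_*(v_*-b)$ is admissible for $e^sS$, and
\[
G_s\le\frac12\int\big|b\circ\Xi_s+\D\Xi_s\,(v_*-b)\big|^2,
\]
again with equality at $s=0$. Differentiating, we find
\[
d\,G^\alpha+(d+2)G^\beta=\int v_*\cdot\big(\D b\,X+\D X\,(v_*-b)\big).
\]
The right-hand side is the integral in \eqref{potX}.
\end{proof}

\section{Vortex nucleation}\label{sec:nucleation}

In this section we consider a sequence of parameters, of potentials satisfying \eqref{W}, and of solutions $u_k$, such that
\begin{equation}\label{seq}
\mu_k\to0,\qquad\eps_k\le\delta_k,\qquad\delta_k/\mu_k^2\to0,\qquad E_k(0)\to0 .
\end{equation}
We omit the index on the parameters. Note that $h\le\delta/\mu\to0$, and that $E_k$ is uniformly bounded by Lemma~\ref{lem:bound}.

\subsection{Weak limits}
Set $M_k=h\,\bar u_k\nabla u_k/|u_k|$ where $u_k\ne0$, and $M_k=0$ elsewhere. Since $\nabla u_k=0$ almost everywhere on $\{u_k=0\}$, we have almost everywhere
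\[
|M_k|=h|\nabla u_k|,\qquad\Pi_k=\Re(M_k\otimes\bar M_k),\qquad\Re M_k=h\nabla|u_k|,\qquad j_k=|u_k|\Im M_k .
\]
The sequence $M_k$ is bounded in $L^\infty_tL^2_x$, and $\||u_k|-1\|_{L^2}\le\|n_k-1\|_{L^2}\lesssim\mu$. Along a subsequence there is therefore a real field $v$ such that
\[
M_k\overset{*}{\rightharpoonup}iv\ \text{ in }L^\infty_tL^2_x,\qquad j_k-\Im M_k\to0\ \text{ in }L^\infty_tL^1_x .
\]
We measure the distance to the potential flow by
\[
F_k(t)=\int\frac12|M_k-iv_*|^2+\frac{(1-n_k)^2}{2\mu^2}+\frac{Wn_k}{\mu^2}.
\]
Along a further subsequence, $F_k$ converges weakly-$*$ in $L^\infty(0,T)$ to some $F\ge0$.

\begin{lemma}\label{lem:limit}
The field $v(t)$ is admissible for almost every $t$, and $E_k-G\overset{*}{\rightharpoonup}F$ in $L^\infty(0,T)$.
\end{lemma}

\begin{proof}
The continuity equation in \eqref{laws} gives $\dv v=0$. Let $\vartheta(t,z)$ be smooth, with compact support in $(0,T)\times\{|z'|<1\}$. Let $H$ be smooth, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. We test the continuity equation with $\vartheta H(z_d/\delta)$. Denoting by a dot the time derivative at fixed $z$, we get
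\[
\iint H(z_d/\delta)\big(n_k\dot\vartheta+(j_k-n_kb)\cdot\nabla\vartheta\big)=-\frac1\delta\iint\vartheta H'(z_d/\delta)\,(j_k-n_kb)\cdot\nu .
\]
The last integrand is supported in $S_\delta$, so the right-hand side is $O(\delta)$ by \eqref{inside}. In the limit,
\[
\iint_{z_d>0}(v-b)\cdot\nabla\vartheta=0,
\]
which says that $v(t)$ is admissible for almost every $t$. Consequently $v-v_*\in\V$ and $\int v_*\cdot v=2G$. The second claim now follows from
\[
E_k=F_k+\int v_*\cdot\Im M_k-G.\qedhere
\]
\end{proof}

\subsection{Irrotational limits carry no excess energy}

\begin{proposition}\label{prop:A}
If $\curl v=0$ in $\{0<t<T,\ z\notin S\}$, then $F=0$ almost everywhere on $(0,T)$.
\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:orth} and \ref{lem:limit}, $v=v_*$. Thus $N_k=M_k-iv_*$ tends weakly-$*$ to zero. Since $G(0)=0$ and $\int Y\cdot v_*=2G$, identity \eqref{potY} can be written
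\[
G(t)-\int Y\cdot v_*=-\int_0^t\!\!\int\big(\partial_tY\cdot v_*+\D Y:v_*\otimes v_*\big).
\]
We subtract this from \eqref{energy}, and use
\[
\Pi_k-v_*\otimes v_*=\Re(N_k\otimes\bar N_k)+v_*\otimes\Im N_k+\Im N_k\otimes v_* .
\]
This gives $E_k(t)-G(t)\le C\int_0^tF_k+\varrho_k(t)$. Here $\varrho_k$ gathers $E_k(0)$ and the terms that are linear in $N_k$ or in $j_k-v_*$, so it tends weakly-$*$ to zero. By Lemma~\ref{lem:limit}, $F(t)\le C\int_0^tF$ for almost every $t$. Gronwall's lemma gives $F=0$.
\end{proof}

\subsection{The plate cannot pull}

\begin{proposition}\label{prop:B}
If $F=0$ almost everywhere on an open interval $I$, then $G=0$ on $I$.
\end{proposition}

\begin{proof}
As $F_k\ge0$, the assumption implies that $F_k\to0$ in $L^1(I)$. Hence $\Pi_k\to v_*\otimes v_*$ and $j_k\to v_*$ in $L^1(I\times K)$, for every compact set $K$.

We modify $X$ near the plate by setting
\[
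X_\delta=X+z_d\,\zeta(z_d/\delta)\dv X_0(z')\,e_d .
\]
On $S_{2\delta}$ we have $X_\delta=(z',0)$. Therefore $X_\delta\cdot\nabla W\le0$ everywhere, and \eqref{mom} yields
\begin{equation}\label{push}
\frac{\dd}{\dd t}\int X_\delta\cdot j_k\ \ge\ \int\big(\partial_tX_\delta\cdot j_k+\D X_\delta:\Pi_k\big)+\int P_k\dv X_\delta .
\end{equation}
The difference $X_\delta-X$ is supported in the slab $\Sigma=\{|z'|\le3,\ |z_d|\le3\delta\}$, of volume $O(\delta)$. Its first derivatives in $(t,x)$ are uniformly bounded, and $|\Delta\dv X_\delta|\lesssim\delta^{-2}$. Using $n^2-1=(n-1)^2+2(n-1)$ and $h/\delta\le1/\mu$, we obtain
\[
\Big|\int P_k\dv X_\delta\Big|\lesssim\int_\Sigma\frac{(n_k-1)^2}{\mu^2}+\Big(\frac1{\mu^2}+\frac{h^2}{\delta^2}\Big)\int_\Sigma|n_k-1|
\lesssim F_k+\frac{\sqrt\delta}{\mu}\sqrt{F_k}.
\]
This tends to zero in $L^1(I)$. The other terms of \eqref{push} converge in the sense of distributions on $I$, by the strong convergence of $j_k$ and $\Pi_k$. Since $X\in\V$, we have $\int X\cdot v_*=0$, and the limit of \eqref{push} is
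\[
0\ \ge\ \int\big(\partial_tX\cdot v_*+\D X:v_*\otimes v_*\big)\qquad\text{on }I .
\]
By \eqref{potX}, $G=0$ on $I$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that the statement fails for $\kappa=1/k$, for every $k\ge3$. This provides a sequence satisfying \eqref{seq}. Along a subsequence, the same conclusion fails for all $k$.

If it is \eqref{excess}, then $\int_IF\le0$ by Lemma~\ref{lem:limit}, so that $F=0$ on $I$.

If it is \eqref{vort}, let $\xi$ be any test function on $\{0<t<T,\ z\notin S\}$ with $|\xi|\le1$. For large $k$, both $\xi$ and $-\xi$ satisfy the conditions on the support and on the norm. Hence $|\iint\xi\cdot\curl j_k|<1/k$. It follows that $\curl v=0$ outside the plate, and $F=0$ by Proposition~\ref{prop:A}.

In both cases, Proposition~\ref{prop:B} contradicts the assumption that $G\not\equiv0$ on $I$.
\end{proof}

\section{Counting vortices}\label{sec:count}

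\begin{proof}[Proof of Corollary~\ref{cor:count}]
By Lemma~\ref{lem:bound}, $h\|\nabla u\|_{L^2}\lesssim1$ and $\|1-n\|_{L^2}\lesssim\mu$ on $[0,T]$.

\medskip\noindent
\textbf{(Level sets).} For $|a|<r$, set $j_a=h\Im\big(\nabla u/(u-a)\big)$. Where $|u|\ge1/2$, we have $|u-a|\ge|u|/2$, so that
\[
|j_a-j|\le h|\nabla u|\,\frac{|1-n+a\bar u|}{|u-a|}\le h|\nabla u|\,\big(4|1-n|+2r\big).
\]
Where $|u|<1/2$, we have $1-n\ge3/4$, and the mean of $|u-a|^{-1}$ over $|a|<r$ is at most $2/r$. There the mean of $|j_a-j|$ is at most $Cr^{-1}h|\nabla u||1-n|$. Altogether,
\[
\frac1{\pi r^2}\int_{|a|<r}\|j_a-j\|_{L^1(Q_\kappa)}\,\dd a\lesssim r+\frac\mu r .
\]
By Markov's inequality and \eqref{vort}, we have $\langle\curl j_a,\xi\rangle\ge\kappa/2$ for all $a$ outside a set of relative measure $C(r+\mu/r)$.

By the theorems of Sard and Fubini, almost every $a$ is a regular value of $u(t)$ for almost every $t$. In that case $\curl j_a(t)$ is $2\pi h$ times the measure $\mathcal H^{d-2}$ on $\{u(t)=a\}$, oriented by the degree. Since $|\xi|\le1$, the claim follows.

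\medskip\noindent
\textbf{(Grids).} Let $\theta_l(x)\in(-\pi,\pi]$ be congruent modulo $2\pi$ to $\arg u(x+se_l)-\arg u(x)$, with $\arg0=0$. By definition,
\begin{equation}\label{deg}
2\pi\deg_s(x)=\theta_1(x)+\theta_2(x+se_1)-\theta_1(x+se_2)-\theta_2(x).
\end{equation}
Write $u_-=u(x)$ and $u_+=u(x+se_l)$. Then
\[
|\theta_l-\Im(\bar u_-u_+)|\lesssim|u_+-u_-|^2+(1-|u_-|^2)^2 .
\]
This is Taylor's formula when $1/2\le|u_-|\le2$ and $|u_+-u_-|\le1/4$. Otherwise the right-hand side is bounded below, and the left-hand side is at most $\pi+|u_-||u_+-u_-|$. By the Cauchy--Schwarz inequality along the edge, it follows that
\[
\Big|\theta_l(x)-\frac1h\int_0^sj_l(x+\sigma e_l)\,\dd\sigma\Big|\lesssim s\int_0^s|\nabla u(x+\sigma e_l)|^2\,\dd\sigma+(1-n(x))^2 .
\]
The $L^1(\R^2)$ norm of the right-hand side is $O(s^2/h^2+\mu^2)$.

We insert this in \eqref{deg} and integrate against $\xi$. For the main term we use Stokes' formula on each square, and in the error terms we move the finite differences onto $\xi$. Since $\|\xi\|_{\mathcal C^2}\lesssim1$, we get
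\[
\Big|\frac{2\pi h}{s^2}\iint\xi\deg_s-\iint\xi\curl j\Big|\lesssim s+\frac hs\Big(\frac{s^2}{h^2}+\mu^2\Big)\lesssim\frac sh+\frac{\eps\mu}s .
\]
This is at most $\kappa/2$ in the stated range of $s$, and \eqref{vort} gives the result.
\end{proof}

\section{Subcritical speeds}\label{sec:sub}

We now prove Theorem~\ref{thm:sub}. Thus $d=2$ and $\delta=\eps$, and we identify $z$ with a complex number. Set $\Lambda=|\log\eps|$. Since $\mu=\eps/h$, the last condition in \eqref{subc} reads
\begin{equation}\label{subc2}
\eps\le(\kappa')^2h^2/\Lambda^2 .
\end{equation}
All constants below are independent of the small number $\kappa'$. By Lemmas~\ref{lem:bound} and \ref{lem:ground}, $E\lesssim\eps/\mu^2$. Hence \eqref{inside} and $h\le1$ give
\begin{equation}\label{inside2}
\|n\|_{L^1(S_\eps)}+\|j\|_{L^1(S_\eps)}\lesssim\eps^2 .
\end{equation}

\subsection{The modulated energy}
Using Lemma~\ref{lem:ground}, we fix $A\ge4$ such that $\eta\ge3/4$ outside $S_{(A-1)\eps}$. We set
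\[
\Omega=\R^2\setminus S_{A\eps},\qquad L=S_{2A\eps},\qquad g(z)=\frac1{(|z^2-1|+\eps)^{1/2}(1+|z|)} .
\]
Direct integration and the exponential decay of $1-\eta$ give
\begin{equation}\label{g}
\int g^4+\int_{|z|\le2/\eps}(1+|z|)^2g^2\lesssim\Lambda,\qquad
\int_L\frac1{|z^2-1|}+\int\big(g^2+(1+|z|)g\big)(1-\eta^2)\lesssim\eps\Lambda .
\end{equation}
Let $\tilde v$ be equal to $v_*$ outside $S_\eps$ and to $0$ on $S_\eps$. By Lemma~\ref{lem:helm}, $|\tilde v|\lesssim g\le\eps^{-1/2}$ and $\int_{S_\eps}|v_*|^2\lesssim\eps\Lambda$. We define
\[
f=\frac u\eta,\qquad m=n-\eta^2,\qquad\Theta=\eta\,(h\nabla f-i\tilde vf),\qquad\mathcal F(t)=\frac12\int|\Theta|^2+\frac1{2\mu^2}\int m^2 .
\]
Then $j=n\tilde v+\Im(\bar u\Theta)$. Multiplying the equation of $\eta$ by $\eta(|f|^2-1)$ and integrating, we obtain the splitting of \cite{LM}:
\begin{equation}\label{split}
E(t)-E(0)=\int\frac{h^2}2\eta^2|\nabla f|^2+\frac{m^2}{2\mu^2}=\mathcal F+\int\tilde v\cdot j-\frac12\int n|\tilde v|^2 .
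\end{equation}

The function $\mathcal F$ is continuous, and $\mathcal F(0)=0$. Let $c_0\in(0,1)$ be a small constant, fixed in the next lemma. Let $[0,T_*]\subset[0,T]$ be the largest interval on which
\begin{equation}\label{boot}
\mathcal F(t)\le c_0h^2/\Lambda .
\end{equation}
We work on this interval. There $\|m\|_{L^2}\le\eps\sqrt{2c_0/\Lambda}$, so that \eqref{g} implies
\begin{equation}\label{basic}
\int g^2|n-1|+\int_Lg^2n\lesssim\eps\Lambda,\qquad\int_Lg|j|\lesssim\eps\Lambda+\sqrt{\eps\Lambda\mathcal F}.
\end{equation}

\begin{lemma}\label{lem:nozero}
If $c_0$ and $\kappa'$ are small enough, then $1/2\le|u|\le2$ on $\Omega$ for $t\le T_*$.
\end{lemma}

\begin{proof}
Let $U$ be a disc of radius $\eps$ centred in $\Omega$, so that $\eta\ge3/4$ on $U$. By the bound on $m$, the mean of $||f|^2-1|$ over $U$ is $O(\sqrt{c_0})$, and $\|f\|_{L^2(U)}\lesssim\eps$. By \eqref{subc2} and \eqref{boot},
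\[
\|\nabla f\|_{L^2(U)}\lesssim\frac{\sqrt{\mathcal F}+\sqrt\eps}h\lesssim\frac{\sqrt{c_0}+\kappa'}{\sqrt\Lambda}.
\]
The Brezis--Gallou\"et inequality \cite{BG}, rescaled to $U$, states that for every $N\ge2$,
\[
\sup_{x,x'\in U}|f(x)-f(x')|\lesssim\sqrt{\log N}\,\|\nabla f\|_{L^2(U)}+\frac\eps N\|\nabla^2f\|_{L^2(U)} .
\]
By Lemmas~\ref{lem:ground} and \ref{lem:H2}, $\|\nabla^2f\|_{L^2(U)}\lesssim\eps^{-C}$. Taking for $N$ a large power of $1/\eps$, we find that the oscillation of $f$ on $U$ is $O(\sqrt{c_0}+\kappa')$. Hence $2/3\le|f|\le2$ on $U$.
\end{proof}

\subsection{Weak estimates on the current}
Let $B(t,x)$ be a fixed smooth field with compact support. We write $B=\nabla^\perp\psi+\nabla p$ as in Lemma~\ref{lem:helm}. Testing the current against the first part uses the absence of vortices. Testing it against the second part uses the continuity equation.

\begin{lemma}\label{lem:weak}
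For $t\le T_*$, with constants depending on $B$,
\begin{align}
\Big|\int_{\R^2\setminus S_\eps}\nabla^\perp\psi\cdot j\Big|&\lesssim\eps\Lambda+\sqrt{\eps\Lambda\mathcal F},\label{sol}\\
\Big|\int_0^t\!\!\int_{\R^2\setminus S_\eps}\nabla p\cdot(j-v_*)\Big|&\lesssim\eps\Lambda,\label{grad}\\
\Big|\int_0^t\!\!\int_{\R^2}B\cdot(j-v_*)\Big|&\lesssim\eps\Lambda+\int_0^t\mathcal F.\label{both}
\end{align}
\end{lemma}

\begin{proof}
Let $\chi_0$ be a cutoff equal to $0$ on $S_{A\eps}$ and to $1$ outside $L$, with $|\nabla\chi_0|\lesssim1/\eps$. Since $\psi=0$ on $S$, the bound on $\nabla\psi$ gives $|\psi|\lesssim\eps g$ on $L$. Hence $|\nabla(\chi_0\psi)|\lesssim g$. By \eqref{basic}, it is enough to prove the bound \eqref{sol} for $\int\nabla^\perp(\chi_0\psi)\cdot j$.

By Lemma~\ref{lem:nozero}, the field $j/n=h\Im(\nabla u/u)$ is irrotational on $\Omega$, and $|j/n|\lesssim g+|\Theta|$ there. It is orthogonal to $\nabla^\perp(\chi_0\psi)$. Indeed, $\psi$ is bounded, so a cutoff at radius $R$ produces an error $O(\|j/n\|_{L^2(|z|>R)})$, which tends to zero. Therefore
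\begin{align*}
\Big|\int\nabla^\perp(\chi_0\psi)\cdot j\Big|&\lesssim\int_\Omega g\,|n-1|\,(g+|\Theta|)\\
&\lesssim\eps\Lambda+\big(\eps^{-1/2}\|m\|_{L^2}+\|g(1-\eta^2)\|_{L^2}\big)\sqrt{\mathcal F}\lesssim\eps\Lambda+\sqrt{\eps\Lambda\mathcal F}.
\end{align*}
This proves \eqref{sol}.

Next, set $q=\chi_1\chi_2p$. Here $\chi_1(z)$ equals $0$ on $S_{\eps/2}$ and $1$ outside $S_\eps$, with $|\nabla\chi_1|\lesssim1/\eps$. The cutoff $\chi_2(z)$ equals $1$ for $|z|\le1/\eps$ and $0$ for $|z|\ge2/\eps$, with $|\nabla\chi_2|\lesssim\eps$. Recall that a dot denotes the time derivative at fixed $z$. The continuity equation, $\dot\eta=0$ and $\dv(v_*-b)=0$ give
\begin{equation}\label{cont}
\frac{\dd}{\dd t}\int qm-\int\dot q\,m=\int\nabla q\cdot\big((j-nb)-(v_*-b)\big).
\end{equation}
Since $\|q\|_{L^2}+\|\dot q\|_{L^2}\lesssim\sqrt\Lambda$, both $\int qm$ and $\int\dot qm$ are $O(\eps)$. We split the right-hand side into two regions.

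On $S_\eps$ we have $|\nabla q|\lesssim1/\eps$, so $j-nb$ contributes $O(\eps)$ by \eqref{inside2}. By Lemma~\ref{lem:orth}, the gradient of $(1-\chi_1)p$ in $\R^2\setminus S$ is orthogonal to $v_*-Y\in\V$. As $Y=b$ on $S_\eps$, this gives
\[
\int_{S_\eps}\nabla q\cdot(v_*-b)=\int_{S_\eps}\nabla p\cdot(v_*-b)=O(\eps\Lambda),
\]
where we used \eqref{g} and Lemma~\ref{lem:helm}.

Outside $S_\eps$, the integrand is $\nabla q\cdot(j-v_*)-(n-1)\,b\cdot\nabla q$. We have $|b||\nabla q|\lesssim(1+|z|)g$, with support in $|z|\le2/\eps$. So the second term contributes $O(\eps\Lambda)$, by \eqref{g} and the bound on $m$. In this region $\nabla q-\nabla p$ is supported in $|z|\ge1/\eps$ and has $L^2$ norm $O(\eps)$, while $\|j-v_*\|_{L^2(\Omega)}\lesssim1$. We may thus replace $\nabla q$ by $\nabla p$ in the first term, at a cost $O(\eps)$. Integrating \eqref{cont} in time proves \eqref{grad}.

Finally, $\nabla^\perp\psi\in\V$ is orthogonal to $v_*$, so that
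\[
\int_{\R^2\setminus S_\eps}\nabla^\perp\psi\cdot v_*=-\int_{S_\eps}\nabla^\perp\psi\cdot v_*=O(\eps\Lambda).
\]
Also $\int_{S_\eps}B\cdot(j-v_*)=O(\eps\Lambda)$. Together with \eqref{sol} and \eqref{grad}, this gives \eqref{both}.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:sub}]
By \eqref{energy} and \eqref{potY},
\begin{equation}\label{final}
E(t)-E(0)-\int Y\cdot j+G(t)=-\int_0^t\!\!\int\Big(\partial_tY\cdot(j-v_*)+\D Y:(\Pi-v_*\otimes v_*)\Big).
\end{equation}
By \eqref{split}, the left-hand side equals
\[
\mathcal F+\int(\tilde v-Y)\cdot j+\frac12\int\big(|v_*|^2-n|\tilde v|^2\big).
\]
The last integral is $O(\eps\Lambda)$ by \eqref{basic}. The decomposition of $Y$ in Lemma~\ref{lem:helm} is $Y=\nabla^\perp\psi+v_*$. So \eqref{sol} and \eqref{inside2} show that the middle term is $O(\eps\Lambda+\sqrt{\eps\Lambda\mathcal F})$.

On the right-hand side of \eqref{final}, only the symmetric part of $\D Y$ matters. It is supported in a bounded subset of $\{|z|\ge4\}$. On this set,
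\[
\Theta_1=h\nabla u-iv_*u=\Theta+hf\nabla\eta
\]
satisfies $\int|\Theta_1|^2\lesssim\mathcal F+\eps$, by Lemmas~\ref{lem:ground} and \ref{lem:nozero}. Moreover,
\[
\Pi-v_*\otimes v_*=\Re(\Theta_1\otimes\bar\Theta_1)+v_*\otimes(j-v_*)+(j-v_*)\otimes v_*-(n-1)\,v_*\otimes v_* .
\]
The first and last terms contribute $O(\mathcal F+\eps\Lambda)$ at each time. The remaining terms of \eqref{final} are estimated by \eqref{both}, applied to the smooth compactly supported field
\[
B=\partial_tY+(\D Y+\D Y^T)v_* .
\]
We arrive at
\[
\mathcal F(t)\lesssim\eps\Lambda+\sqrt{\eps\Lambda\mathcal F(t)}+\int_0^t\mathcal F,\qquad0\le t\le T_* .
\]
By Young's inequality, Gronwall's lemma and \eqref{subc2},
\[
\mathcal F\le C\eps\Lambda\le C(\kappa')^2h^2/\Lambda\qquad\text{on }[0,T_*].
\]
For small $\kappa'$ this strictly improves \eqref{boot}. Hence $T_*=T$, and Lemma~\ref{lem:nozero} gives the lower bound on $|u|$.

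The identity $j=n\tilde v+\Im(\bar u\Theta)$ and \eqref{basic} now give $\|j-v_*\|_{L^2(\Omega)}^2\lesssim\eps\Lambda$. Inserted in \eqref{split}, the same identity gives
\[
E(t)-E(0)=\mathcal F+\frac12\int n|\tilde v|^2+\int\tilde v\cdot\Im(\bar u\Theta)=G(t)+O(\sqrt{\eps\Lambda}).\qedhere
\]
\end{proof}

\appendix

\section{Technical results on the Gross--Pitaevskii equation}

\begin{lemma}\label{lem:ground}
The energy has a unique positive minimizer $\eta$ in $1+H^1$. It satisfies $\eta\le1$ and $\eta-1\in H^k$ for all $k$, and its energy is at most $C\delta/\mu^2$. With $\rho=\dist(z,S_{2\delta})$, we have
\[
|\nabla^k(1-\eta)|\lesssim\eps^{-k}e^{-c\rho/\eps}\qquad\text{for }\rho\ge\eps,\quad k=0,1,2 .
\]
\end{lemma}

\begin{proof}
Replacing $u$ by $\min(|u|,1)$ does not increase the energy. On functions with values in $[0,1]$, the energy controls $\|1-u\|_{H^1}$ and is strictly convex in $u^2$. This gives existence and uniqueness. The minimizer solves
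\[
\frac{\eps^2}2\Delta\eta+(1-\eta^2-W)\eta=0,
\]
which implies its regularity and positivity. A test function equal to $0$ on $S_{2\delta}$ and to $1$ outside $S_{3\delta}$ has energy $O(h^2/\delta+\delta/\mu^2)=O(\delta/\mu^2)$.

Consider a ball of radius $A_0\eps$ disjoint from $S_{2\delta}$. Let $e$ be its first Dirichlet eigenfunction, with maximum $1$. If $A_0$ is large, $\tau e$ is a strict subsolution for $0<\tau\le3/4$. Increasing $\tau$ from $0$, the maximum principle shows that $\eta\ge3/4$ at the centre. Consequently $\frac{\eps^2}2\Delta(1-\eta)\ge1-\eta$ for $\rho>A_0\eps$. The exponential decay follows by comparison, and that of the derivatives by interior elliptic estimates.
\end{proof}

The next bound follows from a modified energy of the kind used in \cite{PTV}.

\begin{lemma}\label{lem:H2}
Under the assumptions of Theorem~\ref{thm:sub}, $\sup_{[0,T]}\|u-1\|_{H^2}\lesssim\eps^{-C}$.
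\end{lemma}

\begin{proof}
We write $\mathcal P$ for any bound of the form $C\eps^{-C}$. Since $h,\mu\in[\eps,1]$, the quantities $E$, $\|W\|_{\mathcal C^1}$ and $\lambda=1/(h\mu^2)$ are at most $\mathcal P$. With $V=n-1+W$, the equation reads
\[
i\partial_tu=-\frac h2\Delta u+\lambda Vu .
\]
It gives $\frac{\dd}{\dd t}\|u-1\|_{L^2}^2\le2\lambda\|V\|_{L^2}\|u-1\|_{L^2}$, so that $\|u-1\|_{H^1}\le\mathcal P$. By the Sobolev embedding, $\nabla(Vu)$ is bounded by $\mathcal P$ in $L^\infty_t(L^2_x+L^{4/3}_x)$. The Strichartz estimates \cite[Theorem 2.3.3]{Caz} then bound $\nabla u$ by $\mathcal P$ in $L^4_tL^4_x\cap L^3_tL^6_x$. Hence
\[
\int_0^T\big\||u||\nabla u|^2\big\|_{L^2}\,\dd t\le\int_0^T\big(\|\nabla u\|_{L^4}^2+\|u-1\|_{L^6}\|\nabla u\|_{L^6}^2\big)\,\dd t\le\mathcal P .
\]
Next, the equation and its time derivative give
\[
\frac{\dd}{\dd t}\|\partial_tu\|_{L^2}^2=-2\lambda\int(\partial_tn+\partial_tW)\Im(\bar u\partial_tu),\qquad
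\Im(\bar u\partial_tu)=\frac h4\Delta n-\frac h2|\nabla u|^2-\lambda Vn .
\]
Since $|\partial_tn|\le2|u||\partial_tu|$, we deduce that
\[
\frac{\dd}{\dd t}\Big(\|\partial_tu\|_{L^2}^2-\frac{\lambda h}4\|\nabla n\|_{L^2}^2\Big)\le\mathcal P\,\|\partial_tu\|_{L^2}\Big(1+\big\||u||\nabla u|^2\big\|_{L^2}\Big).
\]
The equation also gives $\|u-1\|_{H^2}\le\mathcal P(1+\|\partial_tu\|_{L^2})$. By Agmon's inequality,
\[
\|\nabla n\|_{L^2}^2\le\mathcal P\|u\|_{L^\infty}^2\le\mathcal P(1+\|\partial_tu\|_{L^2}).
\]
As $\partial_tu(0)=0$, the number $Z=\sup_{[0,T]}\|\partial_tu\|_{L^2}$ satisfies $Z^2\le\mathcal P(1+Z)$. The lemma follows.
\end{proof}

\section{A technical result on the slit plane}

\begin{lemma}\label{lem:helm}
Let $d=2$, and let $B(t,x)$ be a smooth field with compact support in $[0,T]\times\R^2$. Then $B=\nabla^\perp\psi+\nabla p$ in $\R^2\setminus S$, where $\psi$ is bounded and continuous, $\psi=0$ on $S$, $\nabla^\perp\psi\in\V$, and
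\[
|\nabla\psi|+|\nabla p|\le\frac{C_B}{|z^2-1|^{1/2}(1+|z|)},\qquad|p|+|\dot p|\le\frac{C_B}{1+|z|}.
\]
For $B=Y$ we have $\nabla p=v_*$.
\end{lemma}

\begin{proof}
The map $z=(\omega+\omega^{-1})/2$ is conformal from $\{|\omega|>1\}$ onto $\R^2\setminus S$. It satisfies
\[
\Big|\frac{\dd z}{\dd\omega}\Big|=\frac{|z^2-1|^{1/2}}{|\omega|},
\]
and $|\omega|$ is comparable to $1+|z|$. The pullback $\hat B$ of $B$, viewed as a one-form, is smooth up to the unit circle and has bounded support.

Let $\psi$ be the bounded solution of $\Delta_\omega\psi=\curl\hat B$ that vanishes on the unit circle. It is smooth up to the circle and harmonic near infinity, so that $|\nabla_\omega\psi|\le C_B|\omega|^{-2}$. The field $\hat B-\nabla_\omega^\perp\psi$ is irrotational and $O(|\omega|^{-2})$. It has therefore no circulation, and equals $\nabla_\omega p$ with $|p|\le C_B|\omega|^{-1}$. Returning to the variable $z$ gives the stated bounds. The construction is linear and does not depend on time in this variable, which gives the bound on $\dot p$.

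Since $\nabla\psi\in L^2(\R^2)$ and $\psi=0$ on $S$, we have $\nabla^\perp\psi\in\V$. For $B=Y$, the field $\nabla p$ is thus admissible and irrotational outside $S$. By Lemma~\ref{lem:orth}, it equals $v_*$.
\end{proof}

\end{document}
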